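# The Bayer–Macrì–Toda inequality fails in Picard rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the generalized Bogomolov–Gieseker conjecture of Bayer, Macrì and Toda for threefolds of Picard rank one. It fails, by an arbitrarily large amount, on simply connected threefolds whose Picard group is generated by a very ample class. It fails for slope stable vector bundles of minimal first Chern class, which disproves a conjecture stated by Toda. It also fails on a Calabi–Yau threefold of Picard rank one.

## 1. Introduction

Let $X$ be a smooth complex projective threefold with an ample divisor $H$. Put $\mathrm{ch}^\beta=e^{-\beta H}\mathrm{ch}$ and $\mu=H^2\mathrm{ch}_1/(H^3\mathrm{ch}_0)$. Let $\mathcal T_\beta$ (resp. $\mathcal F_\beta$) consist of the sheaves whose Harder–Narasimhan slopes are all $>\beta$ (resp. $\le\beta$). On the heart $\mathrm{Coh}^\beta(X)=\langle\mathcal F_\beta[1],\mathcal T_\beta\rangle$ define, for $\alpha>0$,
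$$\nu_{\alpha,\beta}=\frac{H\,\mathrm{ch}_2^\beta-\frac{\alpha^2}{2}H^3\mathrm{ch}_0}{H^2\mathrm{ch}_1^\beta}.$$
Division by zero gives $+\infty$. An object $E$ is stable if $\nu_{\alpha,\beta}(A)<\nu_{\alpha,\beta}(E/A)$ for all subobjects $0\ne A\subsetneq E$, and semistable if $\le$ holds.

**Conjecture** ([BMT, Conj. 1.3.1], normalized as in [MS]). *If $E$ is $\nu_{\alpha,\beta}$-stable and $\nu_{\alpha,\beta}(E)=0$, then*
$$\mathrm{ch}_3^\beta(E)\le\frac{\alpha^2}{6}H^2\mathrm{ch}_1^\beta(E).\tag{1}$$

### Previous results

The conjecture holds for $\mathbb P^3$ [Ma], for all Fano threefolds of Picard rank one [Li1], and for abelian threefolds [MP, BMS]. Li [Li2] proved a version for the quintic in the restricted range
$$\alpha^2>(\beta-\lfloor\beta\rfloor)(\lfloor\beta\rfloor+1-\beta).\tag{2}$$

Schmidt [Sc] disproved (1) on the blow-up of $\mathbb P^3$ at a point. Koseki [Ko] and Martinez–Schmidt [MS] gave further counterexamples. All of these threefolds contain a contractible divisor, so their Picard rank is at least two. Martinez and Schmidt single out Picard rank one as a case without counterexamples. They note that the analogous failure on surfaces, caused by negative curves, cannot occur in Picard rank one. To my knowledge this case has remained open.

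The strongest general result is due to Li, Liu, Perry and Zhao [LLPZ, Thm. 1.1]; see [Re, OA] for large-volume statements. Put $\overline\Delta=(H^2\mathrm{ch}_1^\beta)^2-2H^3\mathrm{ch}_0\cdot H\mathrm{ch}_2^\beta$. They find a constant $C=C(X,H)$ such that all tilt-semistable objects satisfy
$$\alpha^2\overline\Delta+4(H\mathrm{ch}_2^\beta)^2-6H^2\mathrm{ch}_1^\beta\cdot\Big(\mathrm{ch}_3^\beta-C\sqrt{\overline\Delta}\Big)\ge0.\tag{3}$$
By [BMS], the original conjecture says that one can take $C=0$.

### New results

**Theorem A.** *Let $t\ge6$ be even and let $\beta=(t-2)/2$. There is a simply connected smooth projective threefold $X$ with $\operatorname{Pic}X=\mathbb ZH$, carrying a sheaf $F$ that is $\nu_{\alpha,\beta}$-stable for all $\alpha>0$ and has*
$$\mathrm{ch}^\beta(F)=H+\frac{t^2-6t+6}{24}H^3 .$$
*Thus (1) fails for all $0<\alpha<\frac12\sqrt{t^2-6t+6}$. One can arrange either of the following:*

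*(i) $H$ is very ample and $X\subset\mathbb P^7$;*

*(ii) $H$ is globally generated, $H^3=6$, and $K_X=(3t-3)H$.*

Letting $\alpha\to0$ in (3) gives $C(X,H)\ge(t^2-6t+6)/24$ on these threefolds. So the correction term of [LLPZ] is necessary in Picard rank one. It is unbounded even for simply connected $X$ with $\operatorname{Pic}X=\mathbb ZH$ and $H^3=6$, and along the family (ii) it grows at least quadratically in $K_X$. Likewise, no threshold $\alpha_0$ independent of $X$ makes (1) true for all $\alpha>\alpha_0$.

The sheaf $F$ is torsion. For torsion-free sheaves, the basic case of the conjecture is [To, Conj. 1.1], which is [BMT, Conj. 7.2.3] for cyclic Picard group. It asserts that if $\operatorname{Pic}X=\mathbb ZH$, and $E$ is slope stable with $c_1(E)=H$ and $H\mathrm{ch}_2(E)>0$, then
$$\mathrm{ch}_3(E)\le \frac{H\mathrm{ch}_2(E)}{3\,\mathrm{ch}_0(E)}.\tag{4}$$
Toda proved this for the quintic.

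**Theorem B.** *There are smooth projective threefolds $X_m$ ($m\ge1$) with $\operatorname{Pic}X_m=\mathbb ZH$, and slope stable vector bundles $E_m$ of rank $5$ with $c_1(E_m)=H$, such that*
$$\frac{H\mathrm{ch}_2(E_m)}{H^3}\longrightarrow\frac1{10},\qquad\frac{\mathrm{ch}_3(E_m)}{H^3}\longrightarrow+\infty .$$
*For $m\gg0$ the bundle $E_m$ violates both (4) and (1).*

In Theorems A and B the parameter $\beta$ is an integer. Hence restricting to the range (2) does not repair the conjecture.

**Theorem C.** *Inequality (1) fails on Braun's Calabi–Yau threefold with $h^{1,1}=h^{2,1}=1$ and fundamental group $SL(2,\mathbb F_3)$. It fails for $\beta=\frac12$ and all $\frac1{24}<\alpha<\frac12$, where $H$ generates the Néron–Severi group modulo torsion.*

The parameters in Theorem C lie outside the range (2). We do not decide the conjecture for complete intersections in $\mathbb P^n$, or for simply connected Calabi–Yau threefolds of Picard rank one.

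### Method

The strategy comes from Sarkar's construction of unstable syzygy bundles in Picard rank one [Sa, Thm. C]. He builds the pathology into a graded ring by an arithmetic choice of weights, and makes the bad locus small. He then cuts out a complete intersection that misses the bad locus, and a Lefschetz theorem gives Picard group $\mathbb Z$.

We use this strategy to hide a negative divisor. An integral surface in a threefold of Picard rank one is ample, but its normalization can still have a very negative normal sheaf. In Theorems B and C the relevant surface splits into components on an étale cover. In Theorem A we replace the étale cover by the ramified cover $s^3=u$, and give $u$ a weight that is small compared with $t$. This kills the fundamental group and changes the violation only by lower order terms.

## 2. Two lemmas

We use the following standard facts [BMT, BMS].

- On $\mathrm{Coh}^\beta(X)$ one has $H^2\mathrm{ch}_1^\beta\ge0$.
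- Harder–Narasimhan filtrations exist for $\nu_{\alpha,\beta}$, and semistable objects satisfy $\overline\Delta\ge0$.
- If $A$ is a subobject in $\mathrm{Coh}^\beta(X)$ of a sheaf $E$, then $A$ is a sheaf in $\mathcal T_\beta$. The kernel of the map of sheaves $A\to E$ lies in $\mathcal F_\beta$, so it is torsion-free.

**Lemma 2.1** (cf. [BMT, §7.2]). *Let $\operatorname{Pic}X=\mathbb ZH$ and $\beta\in\mathbb Z$. Let $E\in\mathcal T_\beta$ have $\mathrm{ch}_1^\beta(E)=H$ and no nonzero subsheaf of dimension $\le1$. Then $E$ is $\nu_{\alpha,\beta}$-stable for all $\alpha>0$.*

*Proof.* Let $0\ne A\subsetneq E$ be a subobject. Then $H^2\mathrm{ch}_1^\beta(A)$ is $0$ or $H^3$. In the first case $A\in\mathcal T_\beta$ has dimension $\le1$, so the map $A\to E$ is zero, which is absurd. In the second case $\nu_{\alpha,\beta}(A)<+\infty=\nu_{\alpha,\beta}(E/A)$. ∎

**Lemma 2.2.** *Let $W$ be the Proj of a finitely generated positively graded $\mathbb C$-domain, with $\dim W=c+3$. Let $U\subset W$ be a smooth open subset. Suppose that $c$ homogeneous elements cut out a smooth threefold $X\subset W$ contained in $U$. Then $\pi_1(X)\cong\pi_1(U)$, and $H^i(U,\mathbb Z)\cong H^i(X,\mathbb Z)$ for $i\le2$.*

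*In particular, if $H^1(U,\mathbb Z)=0$ and $H^2(U,\mathbb Z)$ is generated by the class of a line bundle $H$, then $\operatorname{Pic}X=\mathbb ZH$.*

*Proof.* Replace the equations by suitable powers. Then $X$ is set-theoretically the section of $W$, in some projective embedding, by a linear space $\Lambda$ of codimension $\le c$.

We apply the Lefschetz theorem for smooth quasi-projective varieties [GM, Part II, §1.2]. For an arbitrary such $\Lambda$ and a sufficiently small neighbourhood $\Lambda_\delta$, it says that the pair $(U,U\cap\Lambda_\delta)$ is $(\dim U-c)$-connected. Since $W\cap\Lambda\subset U$, for small $\delta$ the set $U\cap\Lambda_\delta$ equals $W\cap\Lambda_\delta$ and deformation retracts onto $X$. So $(U,X)$ is 3-connected. The last assertion follows from the exponential sequence. ∎

## 3. Proof of Theorem A

### 3.1. The ambient ring

Work with polynomials in $s$ modulo $s^3=u$. For $x=x_0+x_1s+x_2s^2$ put
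$$x^\#=(x_0^2-ux_1x_2)+(ux_2^2-x_0x_1)s+(x_1^2-x_0x_2)s^2 ,$$
so that $xx^\#$ is the norm of $x$. Let $R$ be the quotient of $\mathbb C[u,a,b,x_0,x_1,x_2,y_0,y_1,y_2]$ by the relations $x^\#=ay$, $y^\#=bx$ and $xy=ab$. These are the classical rank one equations of the Freudenthal triple system of a cubic algebra. Explicitly:
$$\begin{array}{lll}
x_0^2-ux_1x_2=ay_0,\quad& y_0^2-uy_1y_2=bx_0,\quad& x_0y_0+u(x_1y_2+x_2y_1)=ab,\\
ux_2^2-x_0x_1=ay_1,& uy_2^2-y_0y_1=bx_1,& x_0y_1+x_1y_0+ux_2y_2=0,\\
x_1^2-x_0x_2=ay_2,& y_1^2-y_0y_2=bx_2,& x_0y_2+x_1y_1+x_2y_0=0.
\end{array}\tag{5}$$
They are homogeneous for the weights
$$\deg u=3,\quad\deg a=1,\quad\deg x_i=t+1-i,\quad\deg y_i=2t+1-i,\quad\deg b=3t+1.$$
Let $P=\mathbb C[u,a,x_2,y_2,b]$, and put $h(T)=(1+T^t+T^{2t})(1+T^{t+1})$.

**Lemma 3.1.** *$R$ is a free $P$-module with basis $1,x_1,x_0,y_1,y_0,x_0y_1$. The degrees of this basis have generating polynomial $h(T)$.*

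*Proof.* Modulo $(u,a,x_2,y_2,b)$, the relations (5) generate the ideal
$$(x_0,x_1)^2+(y_0,y_1)^2+(x_0y_0,\ x_0y_1+x_1y_0,\ x_1y_1).$$
By graded Nakayama, the six elements generate $R$ over $P$.

Fix $c\in\mathbb C^*$ and set $u=c$. Let $X_i,Y_i$ be the values of $x,y$ at the three cube roots of $c$. The relations become
$$X_jX_k=aY_i,\qquad Y_jY_k=bX_i,\qquad X_iY_i=ab\qquad(\{i,j,k\}=\{1,2,3\}).$$
These define the cone over the Segre threefold $(\mathbb P^1)^3\subset\mathbb P^7$, which has degree $6$. Its coordinate ring is finite over the polynomial ring on the four linear forms $a,x_2,y_2,b$, so it has rank $6$ over that ring.

The six generators are therefore independent modulo $u-c$. Thus the coefficients of any $P$-linear relation among them are divisible by every $u-c$, and so vanish. ∎

Let $Z\subset\operatorname{Spec}R$ be the open set where $(a,x_2,y_2,b)\ne0$.

**Lemma 3.2.** *$R$ is a domain. The variety $Z$ is smooth and simply connected, and $H^2(Z,\mathbb Z)=0$.*

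*Proof.* By Lemma 3.1, each of the four charts $a\ne0$, $x_2\ne0$, $y_2\ne0$, $b\ne0$ has dimension $5$.

On $a\ne0$, the equations (5) express $y_0,y_1,y_2,b$ in terms of $a^{\pm1},u,x_0,x_1,x_2$. On $x_2\ne0$, they successively express $x_0,u,y_0,b$ in terms of $x_2^{\pm1},a,x_1,y_1,y_2$. So each of these charts is a five-dimensional closed subscheme of $\mathbb G_m\times\mathbb A^4$, and hence is all of it. The symmetry $x\leftrightarrow y$, $a\leftrightarrow b$ handles the other two charts. Thus $Z$ is smooth.

By freeness, $R$ embeds in $R[a^{-1}]$, and $R/aR$ embeds in
$$(R/aR)[x_2^{-1}]=\mathbb C[x_2^{\pm1},x_1,y_1,y_2].$$
So $R$ is a domain, and $Z_0=\{a=0\}$ is an integral divisor in $Z$ with complement $\mathbb G_m\times\mathbb A^4$.

The group $\pi_1(Z\setminus Z_0)=\mathbb Z$ surjects onto $\pi_1(Z)$. It is generated by any loop along which $a$ has winding number one. The boundary of a small disc transverse to $Z_0$ is such a loop, so $\pi_1(Z)=1$. Finally, $H^2(Z\setminus Z_0,\mathbb Z)=0$, so $H^2(Z,\mathbb Z)$ is generated by the class of $Z_0=\operatorname{div}(a)$. This class is zero. ∎

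### 3.2. The threefold

Take $M=7$ in case (i) and $M=3$ in case (ii). Add variables $z_0,\dots,z_M$ of degree one, and put
$$W=\operatorname{Proj}R[z],\qquad U=\big(Z\times(\mathbb A^{M+1}\setminus0)\big)/\mathbb G_m\subset W .$$
Then $\dim W=M+5$, and $U\to\mathbb P^M$ is a locally trivial bundle with fibre $Z$. By Lemma 3.2, $U$ is smooth and simply connected, and $H^2(U,\mathbb Z)$ is generated by the pullback $H$ of the hyperplane class.

Choose general forms $f_u,f_a,f_x,f_y,f_b\in\mathbb C[z]$ of degrees $3,\,1,\,t-1,\,2t-1,\,3t+1$. Define $X'\subset W$ by
$$u=f_u,\quad a=f_a,\quad x_2=f_x,\quad y_2=f_y,\quad b=f_b .$$
Its coordinate ring $R'=R\otimes_P\mathbb C[z]$ is free over $\mathbb C[z]$, with Hilbert series $h(T)/(1-T)^{M+1}$. So the projection $\varphi:X'\to\mathbb P^M$ is finite and flat of degree $6$.

The five equations are general members of linear systems without base points on $U$. Hence $X'\cap U$ is smooth. The set $X'\setminus U$ is the preimage of $\{f_a=f_x=f_y=f_b=0\}$. It is empty for $M=3$ and has dimension $3$ for $M=7$.

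Put $d=3t+1$. The linear system $R'_d$ embeds $X'$, because $R'_d/z_i^d$ generates the coordinate ring of the chart $z_i\ne0$. Let $X\subset X'$ be cut out by $M-3$ general elements of $R'_d$. Then $X$ is a smooth threefold contained in $U$, defined in $W$ by $M+2$ equations. Lemma 2.2 gives
$$\pi_1(X)=1,\qquad H^2(X,\mathbb Z)=\operatorname{Pic}X=\mathbb ZH .$$

*Case (i).* Consider the length two subschemes of $X'\cap U$ that lie in a fibre of $\varphi$. The reduced ones form a family of dimension $\le7$. By generic smoothness and finiteness of $\varphi$, the locus where $d\varphi$ has a $j$-dimensional kernel has dimension $\le7-j$. So the nonreduced ones form a family of dimension $\le6$.

Containing a given length two subscheme imposes $8$ conditions on four elements of $R'_d$. Hence $X$ contains none of these subschemes, and $\varphi$ embeds $X$ in $\mathbb P^7$.

*Case (ii).* Here $X=X'$, so $H^3=6$. We have $\chi(\mathcal O_X(n))=\sum_j\binom{n-j+3}{3}$, where $j$ runs over the six exponents of $h$. Their mean is $(3t+1)/2$. Comparing the coefficient of $n^2$ with Riemann–Roch gives $K_X=(3t-3)H$.

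### 3.3. The sheaf

Let
$$\widetilde R=\mathbb C[\lambda,\xi,\eta_0,\eta_1,b]\big/(\eta_0^2-\lambda\eta_0\eta_1+\lambda^2\eta_1^2-b\xi),$$
where the variables have degrees $1,\,t-1,\,2t,\,2t-1,\,3t+1$. Substitute
$$u=\lambda^3,\qquad a=0,\qquad x=\xi(\lambda^2+\lambda s+s^2),\qquad y=(s-\lambda)(\eta_0+\eta_1s).$$
Then $x^\#=0$, $xy=0$, and
$$y^\#=(\eta_0^2-\lambda\eta_0\eta_1+\lambda^2\eta_1^2)(\lambda^2+\lambda s+s^2)=bx .$$
So the substitution defines a graded homomorphism $R\to\widetilde R$. It sends $u,x_2,y_2,b$ to $\lambda^3,\xi,\eta_1,b$. Hence $\widetilde R$ is free over $P/(a)$, with basis $\lambda^i\eta_0^j$ for $0\le i\le2$ and $0\le j\le1$.

It follows that the $R'$-module $N=\widetilde R\otimes_P\mathbb C[z]$ is free over $\mathbb C[z]/(f_a)$. Its Hilbert series is $g(T)/(1-T)^{M+1}$, where
$$g(T)=(1-T^3)(1+T^{2t}).$$

Both $R'$ and $N$ are Cohen–Macaulay, so the $M-3$ general equations of $X$ form a regular sequence on each. Call the quotients $R_X$ and $N_X$, and let $F$ be the sheaf on $X$ associated with $N_X$. Since $N_X$ is Cohen–Macaulay of dimension three, $F$ is pure of dimension two. Moreover
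$$h(T)\,\mathrm{Hilb}_{N_X}(T)=g(T)\,\mathrm{Hilb}_{R_X}(T).$$

Thus the K-theory class $h(\mathcal O(-H))\cdot[F]-g(\mathcal O(-H))$ has zero Hilbert polynomial. Since $b_2(X)=b_4(X)=1$, the even rational cohomology of $X$ is spanned by the powers of $H$. By Riemann–Roch, this class therefore has zero Chern character. We obtain
$$\mathrm{ch}(F)=\frac{g(e^{-H})}{h(e^{-H})}=e^{(t-2)H/2}\cdot\frac{2\sinh(3H/2)\,\cosh(tH)}{(1+2\cosh tH)\,\cosh((t+1)H/2)} .$$
With $\beta=(t-2)/2$, this gives
$$\mathrm{ch}^\beta(F)=H+\Big(\frac38+\frac{t^2}2-\frac{t^2}3-\frac{(t+1)^2}8\Big)H^3=H+\frac{t^2-6t+6}{24}H^3 .$$

Since $t$ is even, $\beta$ is an integer. By Lemma 2.1, $F$ is $\nu_{\alpha,\beta}$-stable for every $\alpha>0$, and $\nu_{\alpha,\beta}(F)=0$. For $F$, inequality (1) reads $t^2-6t+6\le4\alpha^2$. This proves Theorem A. ∎

## 4. Proof of Theorem B

The notation of this section is independent of §3. Fix $m\ge1$ and put
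$$a=m^3,\qquad b=m^2,\qquad q=5a+1,\qquad\lambda=qb+a .$$

### 4.1. The threefold and the bundle

Let $\mathbb T=(\mathbb C^*)^5$, with basic characters $e_1,\dots,e_5$, and put $\theta=\sum e_i$. Let $G=\mathbb T\rtimes A_5$. Since $A_5$ is perfect, the character group of $G$ is $\mathbb Z\theta$.

Let $B$ be the polynomial ring on the following variables:

- $x_i$ of weight $qe_i-a\theta$, for $1\le i\le5$;
- $y_{ij}$ of weight $e_i+b\theta$, for $1\le i\le5$ and $1\le j\le4$;
- $z_\gamma$ of weight $\theta$, for $\gamma\in A_5$.

The group $A_5$ permutes the indices $i$ and acts on the $z_\gamma$ by the regular representation. The coordinates of each weight have positive sum. So
$$R=B^{\ker\theta}=\bigoplus_{k\ge0}B_{k\theta}$$
is a finitely generated positively graded domain. Put $W'=\operatorname{Proj}R$ and $W=W'/A_5=\operatorname{Proj}R^{A_5}$.

Let $\Omega\subset\operatorname{Spec}B$ be the open set defined by two conditions: $(y_{i1},\dots,y_{i4})\ne0$ for every $i$, and $z$ lies in no eigenspace of a nontrivial element of $A_5$. These eigenspaces have codimension $\ge30$. So the complement of $\Omega$ is a finite union of linear spaces of codimension $\ge4$.

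For any choice of indices, $z_\gamma\prod_iy_{i,j(i)}$ is a homogeneous element of $R$, and the weights of its factors generate the character lattice of $\mathbb T$. Hence $\Omega$ is a $\mathbb T$-torsor over an open set $U'\subset W'$. The group $A_5$ acts freely on $U'$. So $U=U'/A_5$ is a smooth open subset of $W$, and $\Omega\to U$ is a principal $G$-bundle.

The four-dimensional torus $\ker\theta$ has finite stabilizer at each point where all $x_i\ne0$. Such points are dense in every component of $\operatorname{Spec}B\setminus\Omega$. So the images of these components in $\operatorname{Spec}R$ still have codimension $\ge4$. Thus $W\setminus U$ has codimension $\ge4$.

Let $X=X_m\subset W$ be a threefold cut out by general elements of $R^{A_5}$ of one sufficiently divisible degree. It lies in $U$ and is smooth, as in the Godeaux–Serre construction. Since $\Omega$ is 6-connected, $U$ has the same cohomology as the classifying space of $G$ in degrees $\le2$. Therefore
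$$H^1(U,\mathbb Z)=0,\qquad H^2(U,\mathbb Z)=\operatorname{Hom}(G,\mathbb C^*)=\mathbb Z\theta .$$
By Lemma 2.2, $\operatorname{Pic}X=\mathbb ZH$, where $H$ is the ample class defined by $\theta$.

Let $\pi:Y\to X$ be the preimage of $X$ in $U'$. It is an étale cover, connected by Bertini's theorem. We also write $H$ for $\pi^*H$. The characters $e_i$ define line bundles $L_i$ on $Y$, which are permuted by $A_5$. Their direct sum descends to a rank five bundle $E=E_m$ on $X$ with $c_1(E)=H$.

The $L_i$ have equal slopes, so $E$ is slope semistable. A subsheaf of rank $r<5$ has slope in $\frac1r\mathbb Z$, which cannot equal $\frac15$. So $E$ is slope stable.

### 4.2. Intersection numbers

Let $D_i=\{x_i=0\}\subset Y$. Then $D_i=qL_i-aH$ and $\sum D_i=H$. For $0\le j\le3$ put
$$d_j=\frac{D_1\cdots D_j\,H^{3-j}}{H^3}.$$
Define
$$\psi(s)=\frac{s^3e^{-s}}6,\qquad\Psi(s)=\int_0^s\psi,\qquad I_j=\int_0^\infty e^{-s/\lambda}\,\psi(s)^j\,\Psi(s)^{5-j}\,ds .$$

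**Lemma 4.1.** $d_j=\lambda^jI_j/I_0$.

*Proof.* Let $R^{(j)}=(B/(x_1,\dots,x_j))^{\ker\theta}$. On $U'$, the divisors $x_1=0,\dots,x_j=0$ meet transversally in a dense open subset of $\operatorname{Proj}R^{(j)}$. Since $Y$ is a general complete intersection lying in $U'$, the number $d_j$ is the ratio of the degrees of $\operatorname{Proj}R^{(j)}$ and $\operatorname{Proj}R$. Both rings are domains with nonzero elements of degree one, so
$$d_j=\lim_{h\to0^+}h^{-j}\,\frac{\mathrm{Hilb}_{R^{(j)}}(e^{-h})}{\mathrm{Hilb}_{R}(e^{-h})}.\tag{6}$$
The variables $z_\gamma$ contribute the same factor to both series, and we omit them.

Consider a monomial with exponent $k_i$ in $x_i$ and total degree $l_i$ in $y_{i1},\dots,y_{i4}$. It lies in $R$ exactly when $n=qk_i+l_i$ is independent of $i$. Its degree is then
$$n-a\sum k_i+b\sum l_i=\frac1q\Big(n+\lambda\sum l_i\Big).$$

Put $\varepsilon=\lambda h/q$, and set
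$$p(l)=\binom{l+3}3e^{-\varepsilon l},\qquad \widehat p(n)=\sum_{\substack{0\le l\le n\\ l\equiv n\ (\mathrm{mod}\ q)}}p(l).$$
The Hilbert series of $R^{(j)}$ at $e^{-h}$ is then
$$\sum_{n\ge0}e^{-\varepsilon n/\lambda}\,p(n)^j\,\widehat p(n)^{5-j}.$$

Keep $m$ fixed, and let $\varepsilon\to0$ with $\varepsilon n\to s$. Then $\varepsilon^3p(n)\to\psi(s)$ and $q\varepsilon^4\widehat p(n)\to\Psi(s)$. Both quantities are bounded uniformly in $n$ and in $\varepsilon\le1$. By dominated convergence, the series is asymptotic to
$$\varepsilon^{-1}\,\varepsilon^{-3j}\,(q\varepsilon^4)^{-(5-j)}\,I_j .$$
The ratio of Hilbert series in (6) is therefore asymptotic to $(q\varepsilon)^jI_j/I_0=(\lambda h)^jI_j/I_0$. ∎

As a check, integration by parts gives $d_1=\frac15$, in agreement with $\sum D_i=H$.

Now let $m\to\infty$, so that $\lambda\to\infty$. Since $\Psi(s)\to1$ as $s\to\infty$, we have $I_0/\lambda\to1$. For $j\ge1$ we have $I_j\to c_j:=\int_0^\infty\psi^j\Psi^{5-j}$, which is finite and positive. Hence
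$$d_2\sim c_2\lambda,\qquad d_3\sim c_3\lambda^2 .$$

Put $v_i=D_i-H/5$. Then $\sum v_i=0$ and $L_i=H/5+v_i/q$. Newton's identities give
$$\sum v_i^2=-2\sum_{i<j}v_iv_j,\qquad \sum v_i^3=3\sum_{i<j<k}v_iv_jv_k .$$
Since $A_5$ is 3-transitive, we get
$$\delta:=-\frac{H\sum v_i^2}{q^2H^3}=\frac{20}{q^2}\Big(d_2-\frac1{25}\Big),\qquad
\tau:=\frac{\sum v_i^3}{q^3H^3}=\frac{30}{q^3}\Big(d_3-\frac35d_2+\frac2{125}\Big).$$
Expanding $\pi^*\mathrm{ch}(E)=\sum e^{L_i}$ gives
$$\frac{H\mathrm{ch}_2(E)}{H^3}=\frac1{10}-\frac\delta2,\qquad\frac{\mathrm{ch}_3(E)}{H^3}=\frac1{150}-\frac\delta{10}+\frac\tau6 .$$

We have $q\sim5m^3$ and $\lambda\sim5m^5$. Therefore $\delta\sim4c_2/m\to0$ and $\tau\sim6c_3m\to+\infty$. This proves the two limits in the theorem, so (4) fails for $m\gg0$.

By Lemma 2.1, $E$ is $\nu_{\alpha,0}$-stable for all $\alpha>0$. Its tilt slope vanishes at $\alpha^2=2H\mathrm{ch}_2(E)/(5H^3)$, and at that point (1) is exactly (4). ∎

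## 5. Proof of Theorem C

Let $\Phi=\{\pm e_i\pm e_j\}$ be the set of 24 roots of the lattice $D_4$. Its convex hull is the 24-cell. The two-dimensional faces are triangles, and two roots span an edge exactly when $\langle v,w\rangle=1$. Let $V$ be the toric Fano fourfold of the fan over the faces of this polytope.

We use the following result of Braun [Br, §§3–4]. The group $G=SL(2,\mathbb F_3)$ acts on $V$ by lattice automorphisms, simply transitively on $\Phi$. There is a smooth $G$-invariant anticanonical hypersurface $Y\subset V$ on which $G$ acts freely. It misses the 24 torus-fixed points, which are the only singular points of $V$. The quotient $X=Y/G$ is a Calabi–Yau threefold with $h^{1,1}=h^{2,1}=1$.

Let $\pi:Y\to X$ be the quotient map. Let $D_v\subset Y$, for $v\in\Phi$, be the restrictions of the toric divisors. Put $L=\sum D_v=-K_V|_Y$.

**The divisors $D_v$.** The polytope of $-K_V$ is the Voronoi cell of $D_4$, which has volume $2$. The dual lattice has covolume $\frac12$. So $L^3=4!\cdot4=96$.

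The invariant divisor $\sum D_v$ descends to an effective divisor $S\subset X$, whose class $H$ has $H^3=4$. Since $4$ is cube-free, $H$ generates the Néron–Severi group modulo torsion. Hence $S$ is integral. Then $\pi^{-1}S$ is reduced with at most 24 components, so each of the 24 nonzero divisors $D_v$ is integral.

If $\langle v,w\rangle\le0$, the corresponding toric divisors can meet only at torus-fixed points, so $D_v\cap D_w=\emptyset$. Restricting the relation $\sum_w\langle v,w\rangle D_w\sim0$ to $D_v$ gives
$$\Big(2D_v+\sum_{\langle v,w\rangle=1}D_w\Big)\Big|_{D_v}\sim0,\qquad\text{that is,}\qquad D_v|_{D_v}\sim-L|_{D_v}.$$
Take $\beta=\frac12$ and use the polarization $L$ on $Y$. It follows that
$$\mathrm{ch}^\beta(\mathcal O_{D_v})=D_v\Big(1+\frac{L^2}{24}\Big).$$

Fix $v$ and put $F=\pi_*\mathcal O_{D_v}$. This is a torsion-free sheaf of rank one on $S$, and $\pi^*F=\bigoplus_w\mathcal O_{D_w}$. Hence
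$$\mathrm{ch}^\beta(F)=H+\frac{H^3}{24}.$$
So $\nu_{\alpha,\beta}(F)=0$, and $F$ violates the inequality (1) when $\alpha<\frac12$. It remains to prove that $F$ is stable for $\alpha>\frac1{24}$.

**Step 1: $\mathcal O_{D_w}$ is semistable for $\alpha\ge\frac1{24}$.** This is a form of the wall estimate in [MS]. If $\mathcal O_{D_w}$ is not semistable, it has a nonzero semistable subobject $A$ with $\nu_{\alpha,\beta}(A)>0$.

If $A$ has rank zero, it is a nonzero ideal of $\mathcal O_{D_w}$. The quotient then has dimension $\le1$, so $\nu_{\alpha,\beta}(A)\le0$, a contradiction. So $A$ has rank $r\ge1$, and $L\,\mathrm{ch}_2^\beta(A)>\alpha^2rL^3/2$. Now $\overline\Delta(A)\ge0$ gives
$$\alpha rL^3<L^2\mathrm{ch}_1^\beta(A)\le L^2D_w=\frac{L^3}{24},$$
which is again a contradiction.

**Step 2: $F$ is stable for $\alpha>\frac1{24}$.** Let $0\ne A\subsetneq F$ be a subobject. If $A$ has rank zero, it is a subsheaf of $F$ and $F/A$ has dimension $\le1$. Then $\nu_{\alpha,\beta}(A)<+\infty=\nu_{\alpha,\beta}(F/A)$.

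Suppose that $A$ has positive rank. Étale pullback preserves slopes and slope semistability, so it is exact on the tilted hearts. By Step 1, $\pi^*F$ is $\nu_{1/24,\beta}$-semistable of slope zero. Hence $\nu_{1/24,\beta}(A)\le0$. Since $A$ has positive rank, $\nu_{\alpha,\beta}(A)$ is strictly decreasing in $\alpha$. So for $\alpha>\frac1{24}$ we have $\nu_{\alpha,\beta}(A)<0<\nu_{\alpha,\beta}(F/A)$. ∎

## References

[BMS] A. Bayer, E. Macrì, P. Stellari, *The space of stability conditions on abelian threefolds, and on some Calabi–Yau threefolds*, Invent. Math. 206 (2016).

[BMT] A. Bayer, E. Macrì, Y. Toda, *Bridgeland stability conditions on threefolds I: Bogomolov–Gieseker type inequalities*, J. Algebraic Geom. 23 (2014).

[Br] V. Braun, *The 24-cell and Calabi–Yau threefolds with Hodge numbers (1,1)*, arXiv:1102.4880.

[GM] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988.

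[Ko] N. Koseki, *Stability conditions on product threefolds of projective spaces and Abelian varieties*, arXiv:1703.07042.

[Li1] C. Li, *Stability conditions on Fano threefolds of Picard number one*, arXiv:1510.04089.

[Li2] C. Li, *On stability conditions for the quintic threefold*, Invent. Math. 218 (2019).

[LLPZ] C. Li, Z. Liu, A. Perry, X. Zhao, *Generalized Bogomolov–Gieseker inequalities via Frobenius*, arXiv:2610.18595.

[Ma] E. Macrì, *A generalized Bogomolov–Gieseker inequality for the three-dimensional projective space*, arXiv:1207.4980.

[MP] A. Maciocia, D. Piyaratne, *Fourier–Mukai transforms and Bridgeland stability conditions on abelian threefolds II*, Internat. J. Math. 27 (2016).

[MS] C. Martinez, B. Schmidt, *Bridgeland stability on blow ups and counterexamples*, arXiv:1708.08567.

[OA] OpenAI, *Prescribed large-volume charges on threefolds with trivial canonical bundle*, preprint, 2026.

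[Re] N. Rekuski, *An asymptotic Γ-BMT inequality*, arXiv:2610.31399.

[Sa] S. Sarkar, *Stable and unstable syzygy bundles on certain Picard rank one varieties*, arXiv:2607.10585.

[Sc] B. Schmidt, *Counterexample to the generalized Bogomolov–Gieseker inequality for threefolds*, Int. Math. Res. Not. (2017).

[To] Y. Toda, *A note on Bogomolov–Gieseker type inequality for Calabi–Yau 3-folds*, arXiv:1201.4911.
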